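\documentclass[11pt, a4paper, oneside, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\dK}{d_{\mathrm{K}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\End}{End}

\title{Asymptotic freeness at the optimal scale}
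\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp quantitative form of Voiculescu's asymptotic freeness theorem, with no regularity assumption. For any selfadjoint polynomial in independent $N\times N$ Haar unitary matrices and deterministic matrices, the number of eigenvalues below a given level differs from its free prediction by a sub-Gaussian variable of size $O(\sqrt{\log N})$. With high probability, the Kolmogorov distance to the free model is $O(\log N/N)$. The constants depend only on the length of the polynomial. We deduce eigenvalue rigidity and a local law on the whole upper half-plane, and we extend the Kolmogorov bound to orthogonal matrices, to invariant ensembles and to the Vortex model.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Non-commutative probability describes large random matrices by means of notions of independence. The basic example is due to Voiculescu \cite{Voi91,Voi98}: independent Haar unitary matrices become free from each other, and from deterministic matrices, as the dimension $N$ grows. Free probability therefore predicts the number of eigenvalues of a selfadjoint polynomial in these matrices that fall in an interval, with an error $o(N)$.

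Several refinements of freeness have been designed to describe this error. In the \emph{Vortex model} of C\'ebron and Gilliers \cite{CG}, the random unitary is required to fix a vector, and the correction of order $1/N$ to the moments obeys \emph{cyclic conditional freeness}. Arizmendi, C\'ebron and Gilliers \cite{ACG} found the cumulants of this independence. Their main tool is a multivariate Markov--Krein transform, which compares a tuple of operators with its compression to a hyperplane. In one variable, this comparison is encoded by a \emph{spectral shift function}, a difference of eigenvalue counting functions, which is bounded by one \cite{Kerov}.

These theories concern polynomial test functions. They leave open the question of how many eigenvalues the free prediction actually misplaces. In other words, how large is the spectral shift function between a random matrix and its free model?

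For the sum $A+UBU^*$, Chatterjee \cite{Cha} bounded the fluctuations of the counting function around its mean by $\sqrt{N\log N}$. After earlier work of Kargin \cite{Kar}, Bao, Erd\H{o}s and Schnelli \cite{BES1,BES2} bounded the spectral shift by $N^{\varepsilon}$ in the regular bulk and at regular edges. For polynomials in Wigner matrices, Erd\H{o}s, Kr\"uger and Nemish \cite{EKN} proved the optimal bulk local law under boundedness and stability conditions on a Dyson equation. The estimates available for all polynomials are much coarser. Those of \cite{CGP,Par} require several derivatives of the test function, and the Kolmogorov rate of Banna and Mai \cite{BM} for GUE matrices has an exponent that deteriorates exponentially with the degree. For non-selfadjoint polynomials, convergence of the spectrum on the global scale has been obtained recently, see \cite{CKMYZ,Han}.

The obstacle is that the subordination equations of a general polynomial may be unstable. Its free distribution can have atoms \cite{ACSY} and other singularities, and the deterministic matrices can create structure at every scale. We show that none of this affects the size of the spectral shift.

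\subsection{Main Contributions}

Let $N\geq2$ and $q,d\geq1$. We write $\Mat_N$ for the complex $N\times N$ matrices, $\Tr$ for the trace and $\tr$ for the normalized trace. A \emph{monomial} of degree $l\geq 1$ is an expression
\[
Q=c_0y_1c_1\cdots y_lc_l,\qquad c_j\in\Mat_q\otimes\Mat_N,\quad y_j\in\{u_1^{\pm1},\dots,u_d^{\pm1}\}.
\]
Every selfadjoint polynomial in unitary indeterminates, with deterministic matrix coefficients, can be written
\begin{equation}\label{eq:P}
P=P_0+\sum_{Q}(Q+Q^*),\qquad P_0=P_0^*\in\Mat_q\otimes\Mat_N,
\end{equation}
where the sum runs over a finite family of monomials, which we take to be non-empty. We call $k=q\sum_Q\deg Q$ the \emph{length} of $P$.

Let $U=(U_1,\dots,U_d)$ be independent Haar unitary matrices of size $N$. Replacing $u_i$ by $1_q\otimes U_i$ gives a Hermitian matrix $P(U)$, with eigenvalues $\lambda_1\leq\dots\leq\lambda_{qN}$ and empirical measure $\mu_{P(U)}$. The \emph{free model} $P(u)$ is obtained by taking for the $u_i$ the canonical Haar unitaries of the tracial free product $(\Mat_N,\tr)*L(\mathbb F_d)$, whose trace we denote by $\tau$. Let $\mu_{P(u)}$ be its distribution under $\tr\otimes\tau$. The free model keeps the deterministic matrices, so no convergence of these matrices is needed.

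\begin{definition}[Spectral shift]
The \emph{spectral shift function} of $P$ is
\[
\xi(E)=\#\{j:\lambda_j\leq E\}-qN\,\mu_{P(u)}\big((-\infty,E]\big),\qquad E\in\R.
\]
For $z\in\Mat_q\otimes\Mat_N$ with $\im z>0$ we also set, with the principal logarithm,
\[
\Theta(U)=\im\Tr\log(z-P(U)),\qquad \Theta^{\rm free}=N\im(\Tr\otimes\tau)\log(z-P(u)).
\]
\end{definition}

Recall the sub-Gaussian norm $\|\chi\|_{\psi_2}=\inf\{a>0:\mathbb E\exp(|\chi|^2/a^2)\leq2\}$. Up to a universal factor, it is the least $a$ such that $\mathbb P(|\chi|\geq t)\leq2e^{-t^2/a^2}$ for all $t\geq0$.

\begin{theorem}\label{th:main}
There is a constant $C$, depending only on the length $k$, such that for every $N\geq2$, every $E\in\R$ and every $z$ with $\im z>0$,
\[
\|\xi(E)\|_{\psi_2}\leq C\sqrt{\log N},\qquad \|\Theta(U)-\Theta^{\rm free}\|_{\psi_2}\leq C\sqrt{\log N}.
\]
\end{theorem}
\begin{proof}
See Section \ref{sec:proof}.
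\end{proof}

The constant does not depend on $E$, on $z$, or on the coefficients of $P$, not even through their norms. We write $\dK$ for the Kolmogorov distance. Let $e_j$ be the least $E$ such that $qN\mu_{P(u)}((-\infty,E])\geq j$, with $e_j=-\infty$ for $j\leq0$ and $e_j=+\infty$ for $j>qN$.

\begin{corollary}[Rate of convergence and rigidity]\label{cor:rate}
For every $\gamma>0$ there is $C=C(k,\gamma)$ such that, with probability at least $1-N^{-\gamma}$,
\[
\dK(\mu_{P(U)},\mu_{P(u)})\leq C\,\frac{\log N}{N}
\qquad\text{and}\qquad
e_{j-\lceil C\log N\rceil}\leq\lambda_j\leq e_{j+\lceil C\log N\rceil}\quad\text{for all }j.
\]
\end{corollary}
\begin{proof}
By Fatou's lemma, Theorem \ref{th:main} also bounds the left limits $\xi(E-)$. On $[e_j,e_{j+1})$ the free counting function stays between $j$ and $j+1$. By monotonicity,
\[
\sup_E|\xi(E)|\leq1+\max_{1\leq j\leq qN}\max\big(|\xi(e_j)|,|\xi(e_j-)|\big).
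\]
A union bound gives $\sup|\xi|\leq C\log N$ with the stated probability, and both claims follow.
\end{proof}

\begin{corollary}[Local law]\label{cor:local}
There is $C=C(k)$ such that, for every $z=E+i\eta$ with $\eta>0$ and every deterministic $c\in\Mat_q\otimes\Mat_N$ with $\|c\|\leq1$,
\[
\Big\|\tr\big[c(z-P(U))^{-1}\big]-(\tr\otimes\tau)\big[c(z-P(u))^{-1}\big]\Big\|_{\psi_2}\leq C\,\frac{\sqrt{\log N}}{N\eta}.
\]
\end{corollary}
\begin{proof}
The function $\phi(\lambda)=\Tr\log(z+\lambda\eta c-P(U))-N(\Tr\otimes\tau)\log(z+\lambda\eta c-P(u))$ is holomorphic for $|\lambda|<1$, and the quantity to be estimated is $\phi'(0)/(qN\eta)$. Since
\[
\phi'(0)=\frac{2i}{\pi}\int_0^{2\pi}\im\phi(e^{it}/2)\,e^{-it}\,dt,
\]
the bound follows from Theorem \ref{th:main} and the triangle inequality.
\end{proof}

\begin{remark}
The order $\sqrt{\log N}$ in Theorem \ref{th:main} cannot be improved. For $P=u_1+u_1^*$ and $|E|<2$, the variable $\xi(E)$ is the centered number of eigenvalues of $U_1$ in an arc. It is asymptotically Gaussian with variance $\pi^{-2}\log N$ \cite{Wie}. The rate $\log N/N$ is already the exact order of the Kolmogorov distance for a single Haar unitary matrix \cite{MM} and for a single GUE matrix \cite{CFLW}.
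\end{remark}

The Kolmogorov bound extends to other invariant models. For a polynomial in selfadjoint indeterminates, the length is defined in the same way as above.

\begin{theorem}\label{th:models}
For every $\gamma>0$ there is $C=C(k,\gamma)$ such that each of the following holds with probability at least $1-N^{-\gamma}$.
\begin{enumerate}
\item \emph{(Orthogonal matrices.)} The conclusions of Corollary \ref{cor:rate} hold for independent Haar orthogonal matrices.
\item \emph{(Vortex model.)} If the $U_i$ are independent, and $U_i$ is Haar distributed among the unitaries that fix pointwise a given subspace of dimension at most $r$, then
\[
\dK(\mu_{P(U)},\mu_{P(u)})\leq C\,\frac{r+\log N}{N}.
\]
\item \emph{(Invariant ensembles.)} Let $X_1,\dots,X_d$ be independent random Hermitian matrices whose laws are all unitarily invariant, or all orthogonally invariant. Let $x_1,\dots,x_d$ be bounded selfadjoint variables, free from each other and from $\Mat_N$. If $P$ is a selfadjoint polynomial of length $k$ in selfadjoint indeterminates, then
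\[
\dK(\mu_{P(X)},\mu_{P(x)})\leq C\Big(\frac{\log N}{N}+\sum_{i=1}^d\dK(\mu_{X_i},\mu_{x_i})\Big).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
See Section \ref{sec:models}.
\end{proof}

By (3) and \cite{CFLW}, every selfadjoint polynomial in GUE matrices converges at the rate $\log N/N$, with probability tending to one. To our knowledge, Theorem \ref{th:main} and Corollary \ref{cor:rate} are new even for $A+UBU^*$. We do not treat Wigner matrices with non-Gaussian entries, and we do not track the dependence of $C$ on $k$.

We now describe the strategy. We run a Brownian motion on the unitary group and follow a potential $\Phi$, which predicts the final log-determinant by treating the remaining motion as free. Interpolations between matrices and free variables of this kind come from \cite{CGP,Par,BBH}. The fixed point equation defining $\Phi$ is a matrix-valued form of the characteristics of Biane's free unitary Brownian motion \cite{Bia}. Characteristics have been used to prove local laws in \cite{HL,vSW,AL}, among other works.

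The new ingredient is the regularization. We replace the scalar $i\eta$ by a matrix, chosen through a variational principle so that it smooths over about $m$ eigenvalues \emph{in every direction} of the linearization. Cauchy's inequality then takes the place of any stability hypothesis. The smoothing costs $m$ eigenvalues, the drift of $\Phi$ costs $(\log N)/m$, and its martingale part has variance $\log N$. The three terms balance at $m\approx\sqrt{\log N}$.

\subsection{Organization of the paper}

In Section \ref{sec:sub} we linearize $P$, construct $\Phi$ and estimate its gradient. Section \ref{sec:damping} introduces the regularization. In Section \ref{sec:heat} we show that $\Phi$ almost solves the heat equation, and we prove Theorem \ref{th:main}. Section \ref{sec:models} contains the proof of Theorem \ref{th:models}.

\section{Linearization and subordination}\label{sec:sub}

\subsection{Background and notation}

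From now on $C$ denotes a constant that depends only on $k$ and may change from line to line. For a matrix $S$ we write $\re S=(S+S^*)/2$, and $\|S\|$ is the operator norm. We use four standard facts.
\begin{itemize}
\item \emph{Earle--Hamilton theorem} \cite{EH}. A holomorphic map from a bounded domain of $\C^n$ into a compact subset of that domain has a unique fixed point. Its differential there has spectral radius less than one.
\item \emph{Harnack's inequality.} If $S$ is a holomorphic matrix function on the unit disc with $\re S>0$, then $a^{-1}\re S(0)\leq\re S(\lambda)\leq a\re S(0)$, where $a=(1+|\lambda|)/(1-|\lambda|)$.
\item \emph{Ekeland's principle} \cite{Eke}. If $\Psi$ is continuous and bounded below on a complete metric space and $\theta>0$, there is a point $Y$ with $\Psi(Y')\geq\Psi(Y)-\theta\operatorname{dist}(Y,Y')$ for all $Y'$.
\item \emph{Exponential martingale inequality.} A continuous real martingale started at $0$, with quadratic variation at most $v$, leaves $(-a,a)$ with probability at most $2e^{-a^2/2v}$.
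\end{itemize}

Let $k_i$ be $q$ times the number of occurrences of $u_i^{\pm1}$ in the monomials $Q$ of \eqref{eq:P}, so that $\sum k_i=k$. We discard the unitaries that do not occur; thus $d\leq k$. Set
\[
V_i=\C^{k_i}\oplus\C^{k_i},\qquad V=\bigoplus_iV_i,\qquad \cB=\bigoplus_i\End(V_i),\qquad \bU=\bigoplus_i1_{V_i}\otimes U_i.
\]
We identify $b\in\cB$ with the operator $b\otimes1$ on $V\otimes\C^N$, which commutes with $\bU$. Traces and determinants of elements of $\cB$ are nevertheless taken on $V$. Let $\cE\colon\End(V)\otimes\Mat_N\to\cB$ be the conditional expectation that applies $\mathrm{id}\otimes\tr$ to the diagonal blocks. It satisfies the Schwarz inequality $\cE(S^*bS)\geq\cE(S)^*b\,\cE(S)$ for $b\geq0$ in $\cB$. We put $\|S\|_2^2=\Tr\cE(S^*S)$.

Equip $\mathrm U(N)^d$ with the metric given by $N\Tr(X^*X)$ on each factor. Its diameter is at most $CN$. Sums over $X$ run over the union of orthonormal bases of the $d$ copies of $\mathfrak u(N)$. An element $X$ of the $i$-th copy acts as $1_{V_i}\otimes X$ on $V_i\otimes\C^N$ and as zero on the other summands, so it commutes with $\cB$. We write $\partial_X$ for the derivative along $t\mapsto e^{tX}U$, and $\Delta=\sum_X\partial_X^2$. For every $S$ and every invertible $a\in\cB$,
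\begin{equation}\label{eq:casimir}
\sum_XXSX=-\cE(S),\qquad \sum_X|\Tr(XS)|^2\leq2k\,\|aSa^{-1}\|_2^2.
\end{equation}

Finally, the \emph{amplification} of order $\ell\geq1$ replaces $N$ by $N\ell$ and each deterministic matrix $c$, including $z$, by $c\otimes1_\ell$. It does not change $V$ or $\cB$. We indicate it by an index $\ell$.

\subsection{From polynomials to dissipative pairs}

\begin{definition}[Dissipative pair]
Let $J\in\cB$ be Hermitian, with signature $(k_i,k_i)$ on each $V_i$. A pair $(A,B)$ of operators on $V\otimes\C^N$ is \emph{dissipative} if $A^*JA-B^*JB>0$.
\end{definition}

The next lemma is a variant of the linearization trick \cite{HT}.

\begin{lemma}\label{lem:lin}
Fix $z$ with $\im z>0$. There are $J$ and a dissipative pair $(A,B)$ with the following property. For each $\ell\geq1$, the function $\det(A_\ell-\bU B_\ell)\prod_i\det U_i^{-k_i}$ has a continuous logarithm on $\mathrm U(N\ell)^d$. If $f_\ell$ is this logarithm minus its value at $U=1$, then
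\begin{equation}\label{eq:lin}
\big|\im f_\ell(U)-\Theta_\ell(U)+\ell\,\Theta(1)\big|\leq\ell.
\end{equation}
\end{lemma}
\begin{proof}
Let $\bV$ be block diagonal, with one block $1_q\otimes U_i^{\pm1}$ for each letter $y_j$ of each monomial $Q$. Let $\Lambda$ be the strictly upper triangular block matrix with entry $c_j$ between the letters $y_j$ and $y_{j+1}$ of a same monomial. Let $\alpha$ be the row with entries $c_0$ at the first letters, and $\beta$ the column with entries $c_l$ at the last letters. Then $\sum Q(U)=\alpha\bV(1-\Lambda\bV)^{-1}\beta=\alpha(\bV^*-\Lambda)^{-1}\beta$. Hence
\[
P(U)=P_0+b^*L^{-1}b,\qquad L=\begin{pmatrix}0&\bV-\Lambda^*\\ \bV^*-\Lambda&0\end{pmatrix},\qquad b=\begin{pmatrix}\alpha^*\\ \beta\end{pmatrix},
\]
and $\det L$ is a constant sign. The matrices $z-P(U)$ and $S=L-b(z-P_0)^{-1}b^*$ are the two Schur complements of $\left(\begin{smallmatrix}z-P_0&b^*\\ b&L\end{smallmatrix}\right)$. So $\det S$ is a non-zero constant times $\det(z-P(U))$. Moreover $\|S^{-1}\|$ is bounded uniformly in $U$ and $\ell$, because $\|L^{-1}\|$ and $\|(z-P(U))^{-1}\|$ are. We can thus fix $\delta>0$ such that $\delta\|S^{-1}\|<1$ and $|\Tr\log(1+i\delta S^{-1})|\leq\ell/2$ for all $U$ and $\ell$.

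Exchange the two coordinates attached to each letter of exponent $-1$, and sort the letters by index. This gives
\[
S+i\delta=L_0+\begin{pmatrix}0&W\\ W^*&0\end{pmatrix},\qquad W=\bigoplus_i1_{k_i}\otimes U_i,
\]
where $L_0$ is deterministic and $\im L_0>0$. For $\psi=(\psi_1,\psi_2)$ write $L_0\psi=(j_1,j_2)$, and define
\[
A\psi=(j_1,\psi_1),\qquad B\psi=-(\psi_2,j_2),\qquad \langle J(v_1,v_2),(v_1,v_2)\rangle=\im\langle v_1,v_2\rangle,
\]
with inner products linear in the first variable. Then $A^*JA-B^*JB=\im L_0>0$ and $A-\bU B=(1\oplus W)(S+i\delta)$. The function in the statement is therefore $\det(S+i\delta)$. Up to an additive constant, its logarithm is $\Tr\log(z-P(U))+\Tr\log(1+i\delta S^{-1})$, and \eqref{eq:lin} follows.
\end{proof}

We fix this pair and write $f=f_1$. All the constructions below also apply to its amplifications.

\subsection{The subordination function}

For $Z\in\cB$ put
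\[
A_Z=(1+Z)A,\qquad B_Z=(1-Z)B,\qquad D_Z=A_Z^*JA_Z-B_Z^*JB_Z.
\]
Let $\mathcal Z$ be the set of $Z$ such that $D_{tZ}>0$ and $1-t^2Z^2$ is invertible for all $t\in[0,1]$. It is open and star-shaped about $0$. Let
\[
\mathfrak h=\{h\in\cB:\re(Jh)>0\},\qquad \rho=\re(Jh).
\]
For $h\in\mathfrak h$ and $s\geq0$, set $g=e^{-sh}$. We have
\begin{equation}\label{eq:lyap}
\frac{d}{dr}\,e^{rh^*}Je^{rh}=2e^{rh^*}\rho\,e^{rh},
\end{equation}
so $g^*Jg\leq J$. For $Z\in\mathcal Z$, it follows that $A_Z-g\bU B_Z$ has trivial kernel. Define
\[
R=(A_Z-g\bU B_Z)^{-1},\qquad K_+=A_ZR,\qquad K_-=g\bU B_ZR,\qquad H=K_++K_-,
\]
so that $K_\pm=(H\pm1)/2$. Put also $\tilde H=g^{-1}Hg$ and $\tilde K_\pm=g^{-1}K_\pm g$. We have $\re(JH)=K_+^*JK_+-K_-^*JK_-$, and likewise with tildes. Together with \eqref{eq:lyap}, this gives two Ward identities:
\begin{align}
\re(JH)&=R^*D_ZR+2\int_0^sK_-^*e^{rh^*}\rho\,e^{rh}K_-\,dr,\label{eq:W1}\\
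\re(J\tilde H)&=g^*R^*D_ZRg+2\int_0^s\tilde K_+^*e^{-rh^*}\rho\,e^{-rh}\tilde K_+\,dr.\label{eq:W2}
\end{align}

\begin{proposition}
The equation $h=\cE(H)$ has a unique solution $h=h(s,U,Z)$ in $\mathfrak h$. It is smooth on $[0,\infty)\times\mathrm U(N)^d\times\mathcal Z$ and holomorphic in $Z$.
\end{proposition}
\begin{proof}
Fix $(s,U,Z)$. By \eqref{eq:W1}, the holomorphic map $h\mapsto\cE(H)$ sends $\mathfrak h$ to itself, and $R^*D_ZR\leq\re(J(2A_ZR-1))$. Since $D_Z>0$, this bounds $\|R\|$ independently of $h$. Hence $\|H\|\leq c$ for some $c$ independent of $h$. On the convex domain $\Omega=\{h\in\mathfrak h:\|h\|<2c\}$ the matrix $R^{-1}$ is bounded, so \eqref{eq:W1} bounds $\re(J\cE(H))$ below by a positive constant. The image of $\Omega$ thus lies in a compact subset of $\Omega$. We conclude with the Earle--Hamilton theorem and the implicit function theorem.
\end{proof}

We call $h(s,U,Z)$ the \emph{subordination function}. At this point $\cE(\tilde H)=h$ as well, since $g$ commutes with $h$.

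\begin{definition}[The potential]
Let
\[
F(s,h,U,Z)=\log\Big(\det(A_Z-g\bU B_Z)\prod_i\det U_i^{-k_i}\Big)-\frac N2\log\det(1-Z^2)+\frac{sN}{2}\Tr h,
\]
with continuous branches and an additive constant chosen so that $F(0,h,U,0)=f(U)$. Such branches exist by Lemma \ref{lem:lin}, because $[0,\infty)\times\mathfrak h\times\mathcal Z$ is contractible. The \emph{potential} is
\[
\Phi(s,U,Z)=F(s,h,U,Z)-\frac{sN}{4}\Tr(h^2+1),\qquad h=h(s,U,Z).
\]
\end{definition}

Derivatives of $F$ are always partial derivatives, with $h$ as an independent variable. We write $d_h$ and $d_Z$ for differentials.

\begin{proposition}\label{prop:der}
At $h=h(s,U,Z)$ we have
\begin{align}
\partial_X\Phi&=\partial_XF=-\tfrac12\Tr(XH),\label{eq:dX}\\
d_Z\Phi[W]&=N\Tr\big(W(1-Z^2)^{-1}h\big),\label{eq:dZ}\\
\Delta\Phi-\partial_s\Phi&=\sum_Xd_h(\partial_XF)[\partial_Xh].\label{eq:defect}
\end{align}
The identity $\partial_XF=-\frac12\Tr(XH)$ holds for every $h\in\mathfrak h$.
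\end{proposition}
\begin{proof}
Consider a variation of $(s,h,U)$, and write the resulting variation of $g\bU$ as $Sg\bU$. Then
\begin{equation}\label{eq:var}
\delta F=-\Tr(SK_-)-\tfrac12\Tr S=-\tfrac12\Tr(SH),\qquad \delta H=2K_+SK_-,
\end{equation}
with all traces taken on $V\otimes\C^N$. A variation $W$ of $h$ gives $S=-\int_0^se^{-rh}We^{rh}dr$. When $\cE(H)=h$, this yields $d_hF[W]=\frac{sN}{2}\Tr(Wh)$. So the expression defining $\Phi$ is stationary in $h$, and first derivatives of $\Phi$ may be computed with $h$ fixed. This proves \eqref{eq:dX}. Taking $S=-h$, it also gives
\[
\partial_s\Phi=\frac N2\Tr h^2-\frac N4\Tr(h^2+1)=\frac N4\Tr(h^2-1).
\]

A variation $W$ of $Z$ changes $\log\det(A_Z-g\bU B_Z)$ by
\[
\Tr\big(W(1+Z)^{-1}K_+\big)+\Tr\big(W(1-Z)^{-1}\tilde K_-\big)=N\Tr\big(W(1-Z^2)^{-1}(h-Z)\big).
\]
The second term of $F$ contributes $N\Tr(W(1-Z^2)^{-1}Z)$, which proves \eqref{eq:dZ}.

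Finally, \eqref{eq:var} and \eqref{eq:casimir} give
\begin{equation}\label{eq:lap}
\sum_X\partial_X^2F=-\sum_X\Tr(XK_+XK_-)=N\Tr\big(\cE(K_+)\cE(K_-)\big)=\frac N4\Tr(h^2-1)=\partial_s\Phi.
\end{equation}
Differentiating \eqref{eq:dX} by the chain rule now gives \eqref{eq:defect}.
\end{proof}

\begin{remark}[Changes of basis]
An invertible $a\in\cB$ acts on the data by
\[
(A,B,J,h,Z)\longmapsto(aA,\,aB,\,(a^*)^{-1}Ja^{-1},\,aha^{-1},\,aZa^{-1}).
\]
This conjugates $H$ by $a$, transforms $\rho$ in the same way as $J$, and leaves $F$ and $\Phi$ unchanged. We may therefore work in a basis in which one chosen positive form, such as $\rho$, is the identity. The following norm on variations $W$ of $h$ does not depend on the basis:
\[
|W|_\rho=\|\rho^{-1/2}JW\rho^{-1/2}\|.
\]
We have $h+W\in\mathfrak h$ when $|W|_\rho<1$. If $h$ is the subordination function and $|W|_\rho\leq1/2$, Harnack's inequality therefore gives
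\begin{equation}\label{eq:harnack}
\re\big(J\cE(H)\big)\leq3\rho\qquad\text{for $H$ evaluated at }h+W.
\end{equation}
\end{remark}

\subsection{A priori estimates}

\begin{lemma}\label{lem:apriori}
Let $s>0$, $s_1=\min(s,1)$, $Z\in\mathcal Z$, $h=h(s,U,Z)$ and $\rho=\re(Jh)$.
\begin{enumerate}\item In a basis where $\rho=1$, we have $\|J^{-1}\|\leq\|h\|\leq11s_1^{-1/2}$.
\item In the same basis, $\|H\|_2^2\leq C/s_1$ for $H$ evaluated at any $h+W$ with $|W|_\rho\leq1/2$.
\item If $s\geq8$, then $\sum_X|\partial_X\Phi|^2\leq Ce^{-s/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We take $\rho=1$ throughout.

(1) Apply $\cE$ and the Schwarz inequality to \eqref{eq:W1} and \eqref{eq:W2}. For a unit vector $v\in V$ we obtain
\begin{equation}\label{eq:two}
\int_0^s|e^{rh}(h-1)v|^2dr\leq2,\qquad \int_0^s|e^{-rh}(h+1)v|^2dr\leq2.
\end{equation}
The derivative of $e^{-r(h+1)}v$ is $-e^{-r}e^{-rh}(h+1)v$. The second inequality thus gives $\|e^{-rh}\|\leq e(1+\sqrt2)<7$ for $0\leq r\leq s_1$. The first then gives $s_1|(h-1)v|^2\leq98$, whence the bound on $\|h\|$. Also $1=\re\langle hv,Jv\rangle\leq\|h\|\,|Jv|$, so $\|J^{-1}\|\leq\|h\|$.

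(2) Put $h'=h+W$. Then $\re(Jh')\geq1/2$, and $\|h'\|\leq\|h\|+\|J^{-1}\|/2\leq17s_1^{-1/2}$. So $\|e^{-rh'}\|\leq e^{17}$ for $0\leq r\leq s_1$. By \eqref{eq:W1} at $h'$ and \eqref{eq:harnack}, we get $s_1e^{-34}\cE(K_-^*K_-)\leq3$. The claim follows from $H=2K_-+1$.

(3) Apply \eqref{eq:two} to an eigenvector of $h$ with eigenvalue $\lambda$. If $\re\lambda\geq0$ then $s|\lambda-1|^2\leq2$, and if $\re\lambda\leq0$ then $s|\lambda+1|^2\leq2$. The spectrum of $h$ therefore lies in the discs of radius $1/2$ about $\pm1$. Let $\Pi_\pm\in\cB$ be the two Riesz projections. Since $\|h\|\leq11$, Cramer's rule bounds the resolvent of $h$ by $C$ on the circles of radius $3/4$ about $\pm1$. Hence
\[
\|e^{-rh}\Pi_+\|+\|e^{rh}\Pi_-\|\leq Ce^{-r/4},\qquad r\geq0.
\]
Keeping only $r\in[s-1,s]$ in \eqref{eq:W1} and \eqref{eq:W2} gives $\|e^{sh}K_-\|_2+\|e^{-sh}\tilde K_+\|_2\leq C$. It follows that
\[
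\|\Pi_+K_-\|_2+\|\Pi_-\tilde K_+\|_2\leq Ce^{-s/4}.
\]
By \eqref{eq:lyap}, the form $J$ is positive definite on the range of $\Pi_+$ and negative definite on that of $\Pi_-$. Both projections thus have rank $k_i$ on $V_i$, and $\Tr(X(\Pi_+-\Pi_-))=0$. Since $g$ commutes with $X$ and $\Pi_-$,
\[
\Tr(XH)=\Tr(X\Pi_+H)+\Tr(X\Pi_-\tilde H)=2\Tr\big(X(\Pi_+K_-+\Pi_-\tilde K_+)\big).
\]
We conclude by \eqref{eq:dX} and \eqref{eq:casimir}.
\end{proof}

\section{Damping}\label{sec:damping}

\subsection{The mass matrix}

\begin{definition}[Damping]
A \emph{damping} is a positive definite $Y\in\cB$ with $\|Y^{1/2}J^{-1}Y^{1/2}\|\leq1/100$. Under a change of basis it transforms in the same way as $J$.
\end{definition}

Given a damping, we work in a basis where $Y=1$, so that $\|J^{-1}\|\leq1/100$. For $w\in\cB$ with $\|w\|\leq1/2$ we put
\[
Z_w=J^{-1}(1+w).
\]
In an arbitrary basis, $Z_0=J^{-1}Y$. The next lemma shows that $Z_w\in\mathcal Z$.

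\begin{lemma}\label{lem:damp}
We have $Z_w\in\mathcal Z$. For $Z=Z_w$ and any $h\in\mathfrak h$,
\begin{equation}\label{eq:damp1}
K_+^*K_+\leq2\re(JH).
\end{equation}
For $w=0$ and $h=h(s,U,Z_0)$,
\begin{equation}\label{eq:damp2}
1+h^*h\leq4\rho.
\end{equation}
\end{lemma}
\begin{proof}
Expanding $D_Z$ gives
\[
D_Z=D_0+A_Z^*Y_+A_Z+B_Z^*Y_-B_Z,\qquad Y_\pm=(1\pm Z^*)^{-1}\big(2\re(JZ)\pm Z^*JZ\big)(1\pm Z)^{-1},
\]
where $D_0=A^*JA-B^*JB$. For $Z=Z_w$ we have $2\re(JZ)\geq1$, $\|Z\|\leq3/200$ and $\|Z^*JZ\|\leq9/400$. Hence $Y_\pm\geq1/2$, and $Y_\pm\geq1$ when $w=0$. Since $tY$ is a damping for $0<t\leq1$, the same computation applies to $tZ_w$, and so $Z_w\in\mathcal Z$.

By \eqref{eq:W1} and \eqref{eq:W2}, $\re(JH)\geq K_+^*Y_+K_+$ and $\re(J\tilde H)\geq\tilde K_-^*Y_-\tilde K_-$. The first inequality gives \eqref{eq:damp1}. For $w=0$ and $h=h(s,U,Z_0)$, applying $\cE$ to both gives $4\rho\geq(h\pm1)^*(h\pm1)$. The average of these two inequalities is \eqref{eq:damp2}.
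\end{proof}

With $h=h(s,U,Z_w)$, define
\begin{equation}\label{eq:GM}
G(s,U,w)=(1-Z_w^2)^{-1}hJ^{-1},\qquad M(s,U,w)=\re(hJ^{-1})=J^{-1}\rho J^{-1}>0.
\end{equation}
We omit $w$ when it is zero, and we call $M$ the \emph{mass matrix}. It is the analogue of the product of $\eta$ and the density of states. By \eqref{eq:dZ}, $NG$ is the gradient of $\Phi$ in $w$. Thus, for $\|w\|\leq1/4$ and $w'\in\cB$ with $\|w'\|\leq1$,
\begin{equation}\label{eq:cauchy}
N\Tr\big(w'G(s,U,w)\big)=\frac{8}{2\pi}\int_0^{2\pi}\Phi\big(s,U,Z_{w+e^{it}w'/8}\big)e^{-it}\,dt.
\end{equation}
At $w=0$ the matrix $Z_0=J^{-1}$ is Hermitian. Hence $\re\Tr G=\Tr((1-J^{-2})^{-1}M)$, and
\begin{equation}\label{eq:trG}
\Tr M\leq\re\Tr G\leq2\Tr M.
\end{equation}

\subsection{Choice of the damping}

We now make the mass matrix almost scalar, with a prescribed size.

\begin{proposition}\label{prop:choice}
There is $\varepsilon_0=\varepsilon_0(k)\in(0,1)$ such that, for all $T\geq1$ and $0<\varepsilon\leq\varepsilon_0$, some damping $Y$ satisfies
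\[
\|M(T,1)-\varepsilon\|\leq\varepsilon/8,\qquad \|J\|\leq13/\varepsilon
\]
in a basis where $Y=1$. Here $M(T,1)$ is the mass matrix at $s=T$, $U=1$ and $w=0$.
\end{proposition}
\begin{proof}
The dampings form a non-empty closed subset of the positive definite cone of $\cB$. This cone is complete for the metric $\|\log(Y^{-1/2}Y'Y^{-1/2})\|$, which does not depend on the basis. Consider
\[
\Psi(Y)=\frac1N\re\Phi(T,1,J^{-1}Y)-\varepsilon\log\det Y.
\]
By \eqref{eq:dZ} and \eqref{eq:trG}, the first term increases along each ray $t\mapsto tY$, $0<t\leq1$. It is therefore at least $\re\Phi(T,1,0)/N$. Also $\det Y\leq|\det J|$ for every damping. So $\Psi$ is bounded below.

Let $Y$ be given by Ekeland's principle with $\theta=\varepsilon/16$, and pass to a basis where $Y=1$. The derivative of $\Psi$ at $Y$ in a Hermitian direction $w$ is $\Tr(w(\re G-\varepsilon))$, where $G=G(T,1)$. The direction $w=-1$ stays among the dampings. Hence, by \eqref{eq:trG},
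\[
\Tr M\leq\re\Tr G\leq(2k+1)\varepsilon.
\]
Multiplying \eqref{eq:damp2} on both sides by $J^{-1}$ gives
\[
J^{-2}+(hJ^{-1})^*(hJ^{-1})\leq4M\leq C\varepsilon.
\]
For $\varepsilon_0$ small, $Y$ is thus an interior point of the set of dampings, and all directions are allowed. Taking for $w$ plus or minus a rank one projection gives $\|\re G-\varepsilon\|\leq\varepsilon/16$. The last display also gives $\|G-hJ^{-1}\|\leq C\varepsilon^{3/2}$. The first claim follows for $\varepsilon_0$ small.

Lemma \ref{lem:apriori}(1) says, in any basis, that $J^{-1}\rho J^{-1}\leq121\rho^{-1}$. Hence $JMJ=\rho\leq121M^{-1}$. Since $M\geq7\varepsilon/8$, we obtain $\|J\|\leq13/\varepsilon$.
\end{proof}

\subsection{Removing the damping}

The following lemma is a matrix version of Pleijel's inversion formula \cite{Ple}.

\begin{lemma}\label{lem:remove}
For every damping and every $U$,
\[
\Big|\im f(U)-\im\big(\Phi(0,U,Z_0)-N\Tr G(0,U)\big)\Big|\leq CN\Tr M(0,U).
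\]
\end{lemma}
\begin{proof}
Let $H_0$ be the value of $H$ at $s=0$ and $Z=0$. Then $A_Z-\bU B_Z=(1+ZH_0)(A-\bU B)$. By \eqref{eq:W1}, the matrix $H_0J^{-1}$ has positive definite real part, so its eigenvalues $\zeta_j$ satisfy $\re\zeta_j>0$. For $0\leq t\leq1$,
\[
\Phi(0,U,tZ_0)=f(U)+\sum_j\log(1+t\zeta_j)-\frac N2\log\det(1-t^2J^{-2}).
\]
The last term is real and increasing in $t$. The derivative of the left side at $t=1$ is $N\Tr G$. With $p_j=\zeta_j/(1+\zeta_j)$, we get
\[
\sum_j\im p_j=N\im\Tr G,\qquad \sum_j\re p_j\leq N\re\Tr G.
\]
Since $\re\zeta_j>0$, we have $|p_j|^2\leq\re p_j$. Moreover $|\arg(1+\zeta_j)-\im p_j|\leq C|p_j|^2$. Indeed, for $|p_j|\leq1/2$ this is the Taylor expansion of $-\log(1-p_j)$, and in all cases the left side is at most $\pi/2+1$. Summing over $j$ and using \eqref{eq:trG} proves the lemma.
\end{proof}

\section{Brownian motion on the unitary group}\label{sec:heat}

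\subsection{An approximate heat equation}

For $0<\varepsilon\leq1$ put $\kappa(s)=1+(s+\varepsilon)^{-1}$.

\begin{proposition}\label{prop:heat}
Let $Y=1$ be a damping with $\|J\|\leq13/\varepsilon$. Suppose that $\varepsilon/2\leq M(s,U)\leq2\varepsilon$. Then, at $(s,U,Z_w)$ with $\|w\|\leq1/4$,
\[
\sum_X|\partial_X\Phi|^2\leq C\kappa(s),\qquad |\Delta\Phi-\partial_s\Phi|\leq\frac{C\kappa(s)}{N\varepsilon}.
\]
\end{proposition}
\begin{proof}
The matrix $hJ^{-1}$ is holomorphic in $w$ for $\|w\|<1/2$, with positive real part. By Harnack's inequality,
\[
\varepsilon/14\leq M(s,U,w)\leq14\varepsilon\qquad\text{for }\|w\|\leq3/8.
\]
For such $w$ it follows that $\rho=JMJ\leq C/\varepsilon$.

Let $|W|_\rho\leq1/2$. By \eqref{eq:damp1} and \eqref{eq:harnack}, we have $\|H\|_2^2\leq C/\varepsilon$ at $h+W$. Lemma \ref{lem:apriori}(2) gives the bound $C/\min(s,1)$ in another basis. So in one of these two bases $\|H\|_2^2\leq C\kappa(s)$. By \eqref{eq:casimir},
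\begin{equation}\label{eq:grad}
\sum_X|\partial_XF(s,h+W,U,Z_w)|^2\leq C\kappa(s)\qquad\text{for }\|w\|\leq3/8,\ |W|_\rho\leq1/2.
\end{equation}
The case $W=0$ is the first claim.

We now apply Cauchy's inequality to \eqref{eq:grad} in each of the two variables. In the variable $W$ it gives
\begin{equation}\label{eq:c1}
\sum_X\big|d_h(\partial_XF)[W]\big|^2\leq C\kappa(s)\,|W|_\rho^2\qquad\text{for all }W\in\cB.
\end{equation}
In the variable $w$, we apply $\partial_X$ to \eqref{eq:cauchy} and obtain $\sum_X\|\partial_XG\|^2\leq C\kappa(s)/N^2$ for $\|w\|\leq1/4$. By \eqref{eq:GM}, $J\partial_Xh=J(1-Z_w^2)(\partial_XG)J$. Also $\|\rho^{-1/2}J\|^2=\|M^{-1}\|\leq14/\varepsilon$. Hence
\begin{equation}\label{eq:c2}
\sum_X|\partial_Xh|_\rho^2\leq\frac{C\kappa(s)}{(N\varepsilon)^2}.
\end{equation}
Expand $\partial_Xh$ in the basis $J^{-1}\rho^{1/2}E\rho^{1/2}$ of $\cB$, where $E$ runs over the matrix units. These elements have norm $|\cdot|_\rho$ equal to one, and the coefficients are at most $|\partial_Xh|_\rho$ in modulus. The second claim now follows from \eqref{eq:defect}, \eqref{eq:c1}, \eqref{eq:c2} and the Cauchy--Schwarz inequality.
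\end{proof}

\subsection{Concentration around a deterministic value}

\begin{proposition}\label{prop:conc}
There is $C_0=C_0(k)$ with the following property. If $C_0\sqrt{\log N}\leq m\leq\varepsilon_0N$, there is a real number $\Xi$ such that, for every $\ell\geq1$ and for $U$ Haar distributed in $\mathrm U(N\ell)^d$,
\[
\mathbb P\big(|\im f_\ell(U)-\ell\,\Xi|>C\ell m\big)\leq C\exp\Big(-\frac{\ell^2m^2}{C\log N}\Big).
\]
\end{proposition}
\begin{proof}
Set $\varepsilon=m/N$. By Lemma \ref{lem:apriori}(3) and the bound on the diameter, there is $T$ with $8\leq T\leq C\log N$ such that
\begin{equation}\label{eq:osc}
|\Phi_\ell(T,U,Z)-\Phi_\ell(T,1,Z)|\leq\ell
\end{equation}
for all $\ell$, all $U\in\mathrm U(N\ell)^d$ and all $Z\in\mathcal Z$. Since $\varepsilon\geq1/N$, we have $\int_0^T\kappa(s)\,ds\leq C\log N$.

Choose the damping by Proposition \ref{prop:choice} in dimension $N$, and put
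\[
\Xi=\im\big(\Phi(T,1,Z_0)-N\Tr G(T,1)\big).
\]
At $U=1$, amplification leaves $h$, $G$ and $M$ unchanged, and multiplies $\Phi$ by $\ell$. We use the same damping for all $\ell$.

Let $(U_t)_{0\leq t\leq T}$ be the diffusion on $\mathrm U(N\ell)^d$ with generator $\Delta$, started from the Haar measure. Then $U_T$ is Haar distributed. Write
\[
\Phi_t(w)=\Phi_\ell(T-t,U_t,Z_w),\qquad G_t=G_\ell(T-t,U_t),\qquad M_t=M_\ell(T-t,U_t).
\]
By \eqref{eq:osc} and \eqref{eq:cauchy}, $N\ell\,\|G_0-G(T,1)\|\leq C\ell$. By \eqref{eq:GM}, the difference of two values of $M$ has norm at most that of the corresponding values of $G$. So $\|M_0-\varepsilon\|<\varepsilon/2$ if $C_0$ is large. Let $\sigma$ be the first time at which $\|M_t-\varepsilon\|\geq\varepsilon/2$, and let $\sigma=T$ if there is no such time.

Fix $\|w\|\leq1/4$, and apply It\^o's formula to $\Phi_{t\wedge\sigma}(w)$. By Proposition \ref{prop:heat} in dimension $N\ell$, the total drift is at most
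\[
\frac{C}{N\ell\varepsilon}\int_0^T\kappa(s)\,ds\leq\frac{C\log N}{\ell m}.
\]
The real and imaginary parts of the martingale term have quadratic variation at most $C\log N$. By \eqref{eq:cauchy}, the same two bounds hold for each entry of $N\ell\,G_{t\wedge\sigma}$.

Apply the exponential martingale inequality to $\Phi_{t\wedge\sigma}(0)$ and to these entries, whose number is at most $4k^2$. Outside an event of probability $C\exp(-\ell^2m^2/(C\log N))$, we obtain
\begin{equation}\label{eq:close}
|\Phi_\sigma(0)-\ell\,\Phi(T,1,Z_0)|+N\ell\,\|G_\sigma-G(T,1)\|\leq C\ell+\frac{C\log N}{\ell m}+\frac{\ell m}{20}\leq\frac{\ell m}{10},
\end{equation}
provided $C_0$ is large. When \eqref{eq:close} holds, $\|M_\sigma-\varepsilon\|\leq\varepsilon/8+\varepsilon/10<\varepsilon/2$. By continuity of the paths, this forces $\sigma=T$. Lemma \ref{lem:remove} at $U=U_T$, together with \eqref{eq:close}, then gives $|\im f_\ell(U_T)-\ell\,\Xi|\leq C\ell m$.
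\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{sec:proof}

It remains to identify $\Xi$, which we do by letting $\ell$ tend to infinity. We use Voiculescu's theorem \cite{Voi98} in the following form. Independent Haar unitary matrices are asymptotically $*$-free, in expectation, from each other and from any norm-bounded family of deterministic matrices that has a limit $*$-distribution.

Fix $z$. For $a>0$ large, $\|(z-P(U))/(ia)-1\|$ is bounded by a constant less than one, uniformly in $U$ and $\ell$, and the same holds for the free model. The logarithm is then given by a uniformly convergent power series. Therefore
\[
\lim_{\ell\to\infty}\ell^{-1}\,\mathbb E\,\Theta_\ell(U)=\Theta^{\rm free},\qquad 0\leq\ell^{-1}\Theta_\ell(U)\leq\pi qN.
\]
Let $C_0\sqrt{\log N}\leq m\leq\varepsilon_0N$. By \eqref{eq:lin} and Proposition \ref{prop:conc}, the variable $\ell^{-1}\Theta_\ell(U)$ is within $Cm$ of $\Theta(1)+\Xi$, with probability tending to one as $\ell\to\infty$. Hence $|\Theta^{\rm free}-\Theta(1)-\Xi|\leq Cm$. The case $\ell=1$ of the same two statements now gives
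\begin{equation}\label{eq:tail}
\mathbb P\big(|\Theta(U)-\Theta^{\rm free}|>Cm\big)\leq C\exp\Big(-\frac{m^2}{C\log N}\Big).
\end{equation}
After increasing $C$, this holds for all $m>0$. Indeed, the right side exceeds one for $m<C_0\sqrt{\log N}$, and the event is empty for $m>\varepsilon_0N$ because $|\Theta(U)-\Theta^{\rm free}|\leq\pi qN$. This proves the bound on $\Theta(U)-\Theta^{\rm free}$.

Finally, take $z=E+\sqrt\eta+i\eta$ and let $\eta\downarrow0$. For every real $\lambda$, $\arg(z-\lambda)$ tends to $\pi\mathbf 1_{\lambda>E}$. So $\Theta(U)-\Theta^{\rm free}$ tends to $-\pi\xi(E)$, and Fatou's lemma gives the bound on $\xi(E)$. \qed

\section{Other invariant models}\label{sec:models}

We prove the three parts of Theorem \ref{th:models}. We use the \emph{rank inequality}: if two selfadjoint elements of a tracial von Neumann algebra differ by an element of normalized rank $\delta$, their distributions are at Kolmogorov distance at most $\delta$. Changing each variable of $P$ by normalized rank $\delta$ changes $P$ by normalized rank at most $2k\delta$.

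\subsection{Orthogonal matrices}

A Haar orthogonal matrix can be coupled with a Haar element of $\mathrm{SO}(N)$ so that they differ by rank at most one. It is therefore enough to treat $\mathrm{SO}(N)^d$. We keep the function $\Phi$ and take $z$ scalar. We let $X$ run over the matrices $(E_{ab}-E_{ba})/\sqrt N$, $a<b$, in each factor.

The diameter is still at most $CN$, and the second formula of \eqref{eq:casimir} holds with $4k$ in place of $2k$. The first formula becomes
\[
\sum_XXSX=-\cE(S)+\frac1N\bigoplus_iS_{ii}^{\,t},
\]
where $t$ denotes transposition in the factor $\Mat_N$. Consequently \eqref{eq:lap} and \eqref{eq:defect} acquire the additional term
\[
-\frac1N\sum_i\Tr\big((K_+)_{ii}^{\,t}(K_-)_{ii}\big).
\]
This term does not depend on the basis, and in each basis it is bounded by $\|K_+\|_2\|K_-\|_2$. In the proof of Proposition \ref{prop:heat} we found a basis in which $\|H\|_2^2\leq C\kappa(s)$. That proposition therefore holds with
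\[
|\Delta\Phi-\partial_s\Phi|\leq C\kappa(s)\Big(1+\frac1{N\varepsilon}\Big).
\]
The drift in \eqref{eq:close} is now at most $C\log N$, so Proposition \ref{prop:conc} holds for $C_0\log N\leq m\leq\varepsilon_0N$.

Haar orthogonal matrices are asymptotically free from norm-bounded deterministic matrices that converge in $*$-distribution jointly with their transposes \cite{CS}. This applies to the amplifications, and passes to $\mathrm{SO}(N\ell)$ by the rank one coupling. Section \ref{sec:proof} then gives \eqref{eq:tail} for all $m\geq C_0\log N$. The same tail bound follows for $\xi(E)$ and $\xi(E-)$. This range of $m$ is all that the proof of Corollary \ref{cor:rate} requires, and (1) is proved.

\subsection{The Vortex model}

Let $\mathcal F_i$ be the subspace fixed in the $i$-th factor, and let $U_i'$ be Haar distributed in $\mathrm U(N)$. As a measurable function of the restriction of $U_i'$ to $\mathcal F_i$, choose a unitary $W_i$ that agrees with $U_i'$ on $\mathcal F_i$ and is the identity on the orthogonal complement of $\mathcal F_i+U_i'\mathcal F_i$. Then $U_i=W_i^*U_i'$ fixes $\mathcal F_i$ pointwise. Its law is invariant under right multiplication by the pointwise stabilizer of $\mathcal F_i$, so it is the Haar measure of that group. Since $U_i-U_i'$ has rank at most $2r$, part (2) follows from Corollary \ref{cor:rate} and the rank inequality.

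\subsection{Invariant ensembles}

The last ingredient is a consequence of the converse to the interlacing theorem, which is the finite form of the Markov--Krein correspondence.

\begin{lemma}\label{lem:lip}
Let $x$ and $x'$ be two $d$-tuples of bounded selfadjoint variables. In each tuple, suppose that the variables are free from each other and from $\Mat_N$. Then
\[
\dK(\mu_{P(x)},\mu_{P(x')})\leq C\sum_i\dK(\mu_{x_i},\mu_{x_i'}).
\]
\end{lemma}
\begin{proof}
Let $\nu$ and $\nu'$ be the counting functions of two families of $n$ real numbers, with $|\nu-\nu'|\leq r$ for an integer $r$. The counting functions $\max(\nu-j,\min(\nu,\nu'))$, $0\leq j\leq r$, lead from $\nu$ to $\min(\nu,\nu')$, and each interlaces the previous one. Any spectrum that interlaces that of a Hermitian matrix in this way is obtained from it by a perturbation of rank at most one \cite[Section 4.3]{HJ}. The same argument applies with $\nu'$ in place of $\nu$. Hence there are two Hermitian matrices with counting functions $\nu$ and $\nu'$ that differ by rank at most $2r$.

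Approximate $\mu_{x_i}$ and $\mu_{x_i'}$, within Kolmogorov distance $1/n$, by the uniform measures on $n$ of their quantiles. Realize the $i$-th pair by two such matrices in the $i$-th copy of $\Mat_n$ in the free product $\Mat_N*\Mat_n*\dots*\Mat_n$. The rank inequality gives the claim for the approximations, with an error $C/n$. As $n\to\infty$, the distributions of $P$ converge in moments, with uniformly bounded supports. We conclude because $\dK$ is lower semicontinuous under weak convergence.
\end{proof}

The tuple $(X_i)$ has the same law as $(U_iX_iU_i^*)$, where the $U_i$ are Haar unitary, respectively Haar orthogonal, and independent of everything else. Condition on $(X_i)$, and regard $P((u_iX_iu_i^*)_i)$ as a polynomial of length $2k$ in the $u_i$. Corollary \ref{cor:rate}, or part (1), compares it with its free model at the rate $\log N/N$, with a constant that does not depend on $(X_i)$. In the free model, the variables $u_iX_iu_i^*$ are free from each other and from $\Mat_N$, and their distributions are the $\mu_{X_i}$. Lemma \ref{lem:lip} now gives (3). This completes the proof of Theorem \ref{th:models}. \qed

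\end{document}
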